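\documentclass[a4paper,reqno]{amsart}
\usepackage{enumerate,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand\Step[1]{\par\medskip\noindent{\sc Step~#1.}\quad}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\UU{{\mathcal U}}
\newcommand\EE{{\mathcal E}}

\begin{document}

\title{Finite-time blowup for the generalized KP-II equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the generalized KP-II equation
\[
u_t+\partial_x(u_{xx}+u^p)+\partial_x^{-1}\Delta_y u=0,\qquad (x,y)\in\R\times\R^d .
\]
For every even $p\ge6$ and every $d\ge1$, we prove that there are finite energy solutions, of any prescribed Sobolev regularity, which blow up in finite time at a single point. We give their rate and their profile.

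The starting point is a self-similar solution of the generalized KdV equation whose blow-up time $|y|^k$ depends on the transverse variable. When $k$ is large, the transverse dispersion is of lower order near the singularity. We correct this ansatz to high order and reach an exact solution by backward weighted energy estimates and compactness.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the generalized Kadomtsev--Petviashvili II equation
\begin{equation}\label{KP}
u_t+\partial_x(u_{xx}+u^p)+\partial_x^{-1}\Delta_y u=0
\end{equation}
for a real function of $(x,y)\in\R\times\R^d$, where $p\ge2$ is an integer. Let
\[
X^s=\{u\in H^s(\R^{1+d});\ \partial_x^{-1}u\in H^s(\R^{1+d})\}.
\]
If $s>\frac{d+3}2$, data in $X^s$ generate a unique solution, continuous with values in $X^s$, for a time depending only on their $H^s$ norm, and higher regularity persists. See~\cite{IN} for $d=1$. The proof is the classical energy method, which applies in any dimension because the linear part is a skew-adjoint Fourier multiplier. The energy of~\eqref{KP} is
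\[
\int \frac12u_x^2-\frac12|\partial_x^{-1}\nabla_yu|^2-\frac{u^{p+1}}{p+1}.
\]

Solutions are global when $d=1$ and $p=2$~\cite{Bourgain}. For the KP-I equation, in which the last term of~\eqref{KP} has the opposite sign, a transverse virial identity proves blowup for large enough powers~\cite{TF,Saut,Liu}. That argument fails for~\eqref{KP}, whose quadratic energy is indefinite. The existence of singular solutions of~\eqref{KP} was investigated numerically in~\cite{KS,KP}, where blowup is observed for large powers. To our knowledge it has not been proved for any $p$ and $d$. We answer this question for all even $p\ge 6$.

\begin{thm}\label{T1}
Let $p\ge6$ be even, $d\ge1$, and let $s\ge d+4$ be an integer. There exist $t_0<0$ and a solution $u\in C([t_0,0),X^s)$ of~\eqref{KP} such that
\[
\|u(t)\|_{L^\infty}\to\infty\quad\text{and}\quad\|\partial_xu(t)\|_{L^2}\to\infty\quad\text{as }t\uparrow0 .
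\]
\end{thm}

We deduce this from a more precise statement, which requires some notation. Set $a=\frac2{p-1}$, and let $S^\nu$ be the space of smooth functions with $|F^{(n)}(\xi)|\le C_n\langle\xi\rangle^{\nu-n}$ for all $n\ge 0$. By a \emph{profile} we mean a real solution $W\in S^{-a}$, $W\not\equiv0$, of
\begin{equation}\label{prof}
W'''+\tfrac13(\xi W'+aW)+(W^p)'=0 .
\end{equation}
Given a profile, the function
\begin{equation}\label{defU}
U(\sigma,x)=\sigma^{-\frac a3}W(\sigma^{-\frac13}x),\qquad\sigma>0,
\end{equation}
solves the generalized KdV equation $U_\sigma=\partial_x(U_{xx}+U^p)$, in which $\sigma$ is the time left before blowup.

\begin{thm}\label{T2}
Let $p\ge6$, $d\ge1$, $s\ge d+4$ be integers, let $W$ be a profile, and let $k\ge30(p+s+4)$ be even. There exist $t_0<0$, a solution $u\in C([t_0,0),X^s)$ of~\eqref{KP}, and $\Theta\in C^\infty_c(\R^{1+d})$ equal to $1$ near $0$, such that
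\begin{equation}\label{main}
\|u(t)-\Theta\,U(|y|^k-t,x)\|_{L^\infty\cap H^1}\lesssim|t|^{-\frac2k}.
\end{equation}
As $t\uparrow0$,
\begin{equation}\label{rates}
|t|^{\frac2{3(p-1)}}\|u(t)\|_{L^\infty}\to\|W\|_{L^\infty},\qquad
|t|^{\frac{p+3}{6(p-1)}-\frac d{2k}}\|\partial_xu(t)\|_{L^2}\to b_0
\end{equation}
for some $b_0>0$, and $u(t)$ converges in $H^s(\{|(x,y)|>\epsilon\})$ for every $\epsilon>0$.
\end{thm}

\begin{rem}
A few comments are in order.
\begin{enumerate}[{\rm (i)}]
\item Theorem~\ref{T1} follows from Theorem~\ref{T2} and Proposition~\ref{Pprof}, which provides a profile for even $p\ge6$. For odd $p\ge7$, our result is conditional on the existence of a profile.
\item The profile is only a tool here, and we claim no priority for it. Koch~\cite{Koch} constructed finite energy profiles for real $p$ slightly larger than $5$, and Lan~\cite{Lan} proved stable blowup for the generalized KdV equation in that range. We need an integer exponent, so we include a proof.
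\item The singular region has size $|t|^{1/3}$ in $x$ and $|t|^{1/k}$ in $y$. The scaling of~\eqref{KP} would give $|t|^{2/3}$ in $y$.
\item The flatness $k$ depends on $s$, and we do not obtain $C^\infty$ solutions. We do not address stability or the powers $p\le5$.
\end{enumerate}
\end{rem}

The method comes from the work of Cazenave, Martel and Zhao~\cite{CMZ} on $u_t=i\Delta u+|u|^\alpha u$. They let the blow-up time of an ODE depend in a flat way on the space variable, so that the dispersion becomes negligible. They then solve backwards from times close to the singularity and pass to the limit, following~\cite{Merle,Martel}. Here the generalized KdV equation takes the place of the ODE.

Two difficulties appear. First, the backward flow is not dissipative, and energy estimates lose a power of $|t|$. As in~\cite{CHM,CMZ2}, we compensate by refining the ansatz, which now requires inverting the linearized KdV flow. Second, $\partial_x^{-1}$ spreads each correction along a half-line, on which it neither decays nor is smooth at $t=0$. We place these tails on the side $x>0$. The backward KP-II flow carries them away from the singularity, a fact we exploit through a monotone weight in the spirit of~\cite{Kato,dBM}. On the side $x<0$ we close the ansatz by a formal Cauchy--Kovalevskaya expansion in $y$.

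For parabolic equations, anisotropic singularities built on lower-dimensional ones were obtained by different methods in~\cite{CGM,CMR,MRS}.

Section~\ref{sP} constructs the profile and Section~\ref{sL} solves the linearized equation around $U$. The ansatz is built in Section~\ref{sA}. The backward estimates occupy Section~\ref{sE}, and Section~\ref{sF} concludes.

\section{The self-similar profile}\label{sP}

From now on $p\ge6$, so that $0<a\le\frac25$.

\begin{prop}\label{Pprof}
If $p\ge6$ is even, there exists a profile.
\end{prop}

We begin with two linear estimates. Given a real $q\in S^{-2}$ and $\lambda\in\C$, set
\[
L_\lambda F=F'''+\tfrac\xi3F'-\lambda F+(qF)',\qquad
|F|_\xi^2=|F''|^2+\tfrac\xi3|F'|^2+|F''+\tfrac\xi3F|^2\quad(\xi\ge1).
\]

\begin{lem}\label{Llin}
\begin{enumerate}[{\rm (i)}]
\item Let $\lambda$ stay in a bounded set, let $\nu$ be large and $R\ge1$. If $|G|\le\xi^{-\nu-1}$ on $[R,\infty)$, then $L_\lambda F=G$ has exactly one solution with $|F|_\xi=O(\xi^{-\nu})$. It satisfies $|F|_\xi\le C\xi^{-\nu}$ with $C$ independent of $R$, and it is holomorphic in $\lambda$ if $G$ is.
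\item Suppose $b(r)\ge\kappa r$ for large $r$, with $\kappa>0$. If $F$ grows at most polynomially and $F''-bF=O(r^\nu)$ as $r\to\infty$, then $F=O(r^{\nu-1})$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\xi|F|+\xi^{1/2}|F'|\lesssim|F|_\xi$, the equation gives $\big|\frac d{d\xi}|F|_\xi\big|\le\frac C\xi|F|_\xi+C|G|$. Part (i) follows by solving with zero data at points tending to $\infty$. For (ii), compare the real and imaginary parts of $\pm F$ with the supersolution $Cr^{\nu-1}+\epsilon e^r$, and let $\epsilon\to0$.
\end{proof}

In the rest of this section we regard $W$ as a function of $r=-\xi$, and we set
\[
V=W_r,\qquad Y=\tfrac r3W-W^p-W_{rr},\qquad H=\tfrac12V^2-\tfrac r6W^2+\tfrac1{p+1}W^{p+1}+YW.
\]
Equation~\eqref{prof} gives
\begin{gather}
V_r=\tfrac r3W-W^p-Y,\q\mathstrut\qquad Y_r=\tfrac{1-a}3W,\qquad H_r=\tfrac{1-2a}6W^2,\label{sys}\\
V_{rr}=\big(\tfrac r3-pW^{p-1}\big)V+\tfrac a3W.\label{eqV}
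\end{gather}
The first equation in~\eqref{sys} describes an oscillator with slowly varying parameters. The next lemma states that small oscillations around its stable equilibrium remain small.

\begin{lem}\label{Ltrap}
There exists $\epsilon>0$ with the following property. Suppose that at some point $r$ there is $w>0$ such that $\frac r3w-w^p=Y$, that $Q:=pw^{p-1}-\frac r3>0$, and that $z:=pw^{p-1}/Q$ satisfies
\begin{equation}\label{trap}
z<2,\qquad Q^{-3}<\epsilon^4z,\qquad\Big(\frac Ww-1\Big)^2+\frac{V^2}{w^2Q}<\epsilon^2z .
\end{equation}
Then $W$ exists on $[r,\infty)$.
\end{lem}

\begin{proof}
Continue $w$ by the implicit function theorem. A dot denotes $Q\frac d{dr}$. Set
\[
\Omega=Q^{3/2},\qquad A=\frac Ww-1,\qquad B=\frac V{w\sqrt Q}-\frac a{3\Omega},\qquad n^2=A^2+B^2 .
\]
We work on the maximal interval where $z\le2$, $Q^{-3}\le2\epsilon^4z$ and $n^2\le4\epsilon^2z$, and we improve these three bounds. By~\eqref{sys},
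\[
\frac{\dot w}w=\frac{a-(1-a)A}3,\qquad\frac{\dot Q}Q=\frac{2z-1}3+O(n),\qquad\frac{\dot z}z=1-\frac{2z}3+O(n).
\]
Thus $z$ stays below $2$. Moreover $\dot z\ge z/4$ as long as $z\le1$, so the integral of $n\le2\epsilon\sqrt z$ with respect to $dr/Q$ is $O(\epsilon)$ during that phase. The logarithmic derivative of $Q^{-3}/z$ is $-\frac43z+O(n)$, which is negative once $z\ge1$. Hence $Q^{-3}\le(1+C\epsilon)\epsilon^4z$.

Next, let $g(A)=A+\frac zp[(1+A)^p-1-pA]$, $\alpha=\frac{1-2a}3$ and $\beta=\frac16-\frac a3-\frac z3$. Then
\[
\dot A=\Omega B+\alpha A+O(n^2),\qquad\dot B=-\Omega g(A)+\beta B+O(n^2+\Omega^{-1}).
\]
The function $\mathcal V=B^2+2\int_0^Ag+(\alpha-\beta)\Omega^{-1}AB$ therefore satisfies $\mathcal V=(1+O(\epsilon))n^2$ and
\[
\dot{\mathcal V}=\big(\tfrac12-a-\tfrac z3\big)\mathcal V+O(n^3+n\Omega^{-1}).
\]
Let $\bar z=\min(z,\frac32)$. Initially $\mathcal V<2\epsilon^2\bar z$. Whenever $\mathcal V\ge\epsilon^2\bar z$, the logarithmic derivative of $\mathcal V/\bar z$ is at most $-a+C\epsilon<0$. So $\mathcal V\le2\epsilon^2\bar z$, and $n^2\le3\epsilon^2z$. The three bounds persist, and they keep $w$, $1/w$, $W$ and $V$ bounded on bounded intervals.
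\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pprof}]
We use a shooting argument.

\Step1 The shooting family.\quad
For $c\ge0$, consider
\[
F'''+\tfrac13(\xi F'+aF)+c^{p-1}(F^p)'=0 .
\]
It has a unique formal solution $\xi^{-a}(1+\sum_{j\ge1}b_j\xi^{-3j})$, with $b_j$ polynomial in $c$. Truncate the series at high order and apply Lemma~\ref{Llin}(i) with $q=0$. For a remainder $G$, the nonlinear terms are $O(\xi^{-5/2}|G|_\xi)$. The contraction principle thus gives a unique solution $F_c$ near $\xi=+\infty$ with this expansion, and $F_c$ is continuous in $c$. The order of truncation is arbitrary, so the equation shows that the expansion can be differentiated. By uniqueness,
\[
F_0=\Gamma(a)^{-1}\int_0^\infty\ell^{a-1}e^{\ell r-\ell^3}d\ell .
\]
For $c>0$, extend $W_c=cF_c$ to a maximal solution of~\eqref{prof}. Let $\mathcal B$ be the set of $c>0$ for which $W_c$ blows up at a finite $r$.

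\Step2 An a priori bound.\quad
Let $c$ range in a compact set. Choose $r_0<0$ such that all $W_c$ are defined on $(-\infty,r_0]$, and put $h=(1+r-r_0)^{a/2}$. If $M\ge1$ and $|W|\le Mh$ on $[r_0,r]$, then~\eqref{sys} gives $|Y|\le CMh^p$ and $|H|\le CM^2h^{p+1}$ at $r$. There is therefore a large $M_0$ such that, for $M\ge M_0$:
\begin{itemize}
\item the equality $W(r)=Mh(r)$ contradicts the definition of $H$;
\item the equality $W(r)=-Mh(r)$ implies $W_{rr}\le-\frac12W^p$, since $p$ is even.
\end{itemize}
Let $\tau_c\le\infty$ be the first $r\ge r_0$ at which $|W_c|=M_0h$. If $\tau_c<\infty$, then $W<0$ and $(|W|/h)_r\ge0$ at $\tau_c$. From then on $|W|$ is convex while $h$ is concave, so $|W|/h$ increases and $W$ blows up. If $\tau_c=\infty$, then $W$ is global. Consequently $\mathcal B=\{c;\ \tau_c<\infty\}$ is open, and $\tau_c$ is locally bounded on $\mathcal B$. For $1\le r\le\tau_c$,
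\begin{equation}\label{apriori}
|W|\le Cr^{\frac a2},\qquad|V|\le Cr^{\frac{1+a}2},\qquad|Y|\le Cr^{1+\frac a2}.
\end{equation}

Let $\omega_0=p^{-a/2}$ and $\Phi(\omega)=\frac\omega3-\omega^p$. By convexity, $W^p\ge rW-\frac{p-1}p\omega_0r^{1+a/2}$. With~\eqref{sys} and $b=\frac{1-a}2$, this yields
\[
(r^bY)_r\le b\,\tfrac{p-1}p\,\omega_0r^{1/2}-br^{b-1}V_r .
\]
We integrate, using~\eqref{apriori} and an integration by parts for the last term. Since $\frac{1-a}3\frac{p-1}p\omega_0=\Phi(\omega_0)$, we get
\begin{equation}\label{Ybound}
Y\le(\Phi(\omega_0)+o(1))\,r^{1+\frac a2}\qquad\text{for }1\le r\le\tau_c,
\end{equation}
where $o(1)\to0$ as $r\to\infty$, uniformly in $c$. The function $\Phi$ is strictly concave and is maximal at $(3p)^{-a/2}<\omega_0$. Hence, for large $r\le\tau_c$, the equation $\frac r3w-w^p=Y$ has two roots, and the larger one satisfies
\begin{equation}\label{center}
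Q\ge\tfrac r2,\qquad1<z\le\tfrac53 .
\end{equation}

\Step3 The set $\mathcal B$ contains all small $c$ and no large $c$.\quad
Fix $c$ and let $r\to-\infty$. The root $w>0$ satisfies $W/w-1=O(|r|^{-3})$, and
\[
Q\sim\frac{|r|}3,\qquad z\sim\frac{3pc^{p-1}}{|r|^3},\qquad\frac{V^2}{w^2Q}\sim\frac{3a^2}{|r|^3}.
\]
If $c$ is large,~\eqref{trap} holds for very negative $r$, so $c\notin\mathcal B$.

Now let $c\to0$. All derivatives of $F_0$ with respect to $r$ are positive. So at $r=1$ the quantities $W,V,V_r$ are positive and of size $c$. By~\eqref{eqV}, the inequalities $V\ge\kappa W>0$ and $V_r\ge\kappa V$ persist, for a small fixed $\kappa$, as long as $pW^{p-1}\le r/6$. Thus $W$ grows exponentially until a first point $r_c$ where $pW^{p-1}=r_c/6$, and $r_c\to\infty$. By~\eqref{sys}, at $r_c$ we have
\[
|Y|\le CW,\qquad-Ce^{-2\kappa r_c}W^2\le H\le CW^2 .
\]
Let $\epsilon=r_c^{-3/2}$ and $r=r_c+\tau r_c^{-1/2}$. Rescale by $W=r_c^{a/2}\omega$, $Y=r_c^{1+a/2}\tilde Y$, $H=r_c^{1+a}\tilde H$. Then
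\begin{gather*}
\omega''=\tfrac{1+\epsilon\tau}3\omega-\omega^p-\tilde Y,\qquad\tilde Y'=\tfrac{1-a}3\epsilon\omega,\qquad\tilde H'=\tfrac{1-2a}6\epsilon\omega^2,\\
\tfrac12\omega'^2=\tilde H+\tfrac{1+\epsilon\tau}6\omega^2-\tfrac1{p+1}\omega^{p+1}-\tilde Y\omega .
\end{gather*}
At $\tau=0$ we have $\omega=(6p)^{-a/2}$, $\omega'>0$, $|\tilde Y|+|\tilde H|\le C\epsilon^{2/3}$ and $\tilde H\ge-o(\epsilon)$. Hence $\omega$ converges locally uniformly to the homoclinic solution of $\omega''=\Phi(\omega)$. At some bounded $\tau_1>0$ we therefore have $\omega=\omega(0)$, $\omega'<0$, $|\tilde Y|\le C\epsilon^{2/3}$ and, because $a<\frac12$, $\tilde H\ge c_1\epsilon$ with $c_1>0$ fixed.

For $\tau\ge\tau_1$, as long as $-1\le\omega\le\omega(0)$ and $8\tilde Y^2\le c_1\epsilon$, we have
\[
\tfrac12\omega'^2\ge c_1\epsilon+\tfrac18\omega^2-|\tilde Y\omega|\ge\tfrac12c_1\epsilon+\tfrac1{16}\omega^2 .
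\]
Then $\int|\omega|\,d\tau\le C$, so $\tilde Y$ remains $O(\epsilon^{2/3})$ and $\omega$ decreases to $-1$. At that point $W$, $V$ and $V_r+W^p$ are negative. They stay negative, since $(V_r+W^p)_r=\frac13(rV+aW)$. Thus $W_{rr}<-W^p$ and $c\in\mathcal B$.

\Step4 The threshold solution.\quad
Let $c_*=\sup\{c;\ (0,c)\subset\mathcal B\}\in(0,\infty)$. As $\mathcal B$ is open, $W_{c_*}$ is global. Condition~\eqref{trap} is open, so no $W_c$ with $c\le c_*$ ever satisfies it.

Fix a large $R$ with $V_{c_*}(R)\ne0$. For $c\le c_*$ close to $c_*$, let
\[
Z_c=\{r\ge R;\ V_c=0,\ (V_c)_r\le0,\ pW_c^{p-1}\ge r/3\}\subset(R,\tau_c).
\]
At a point of $Z_c$, the first equation in~\eqref{sys} shows that $W\ge w$, where $w$ is the root in~\eqref{center}. Equality would imply~\eqref{trap}. So $W>w$, and the two inequalities defining $Z_c$ are strict. The points of $Z_c$ are therefore nondegenerate maxima, which persist when $c$ varies. Since $\tau_c$ is locally bounded on $\mathcal B$, the cardinality of $Z_c$ is finite and locally constant for $c<c_*$. It is then constant, and $Z_{c_*}$ is finite.

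Write $W=W_{c_*}$ and let $r_n\to\infty$. By~\eqref{apriori} and~\eqref{Ybound}, a subsequence of $r_n^{-a/2}W(r_n+\tau r_n^{-1/2})$ converges in $C^2_{\rm loc}$ to a bounded solution of $\omega''=\Phi(\omega)-\tilde Y$, where the constant $\tilde Y$ is at most $\Phi(\omega_0)$. A nonconstant bounded solution is periodic or homoclinic. It has a nondegenerate maximum above the larger equilibrium, which would make $Z_{c_*}$ unbounded. The larger equilibrium itself is excluded by Lemma~\ref{Ltrap}. So the limit is the smaller equilibrium, which lies below $(3p)^{-a/2}$ by a fixed amount. We conclude that, for some $\kappa>0$,
\[
\kappa r\le b(r):=\tfrac r3-pW^{p-1}\le Cr\qquad\text{for large }r .
\]

\Step5 Decay.\quad
By~\eqref{apriori} and the equation, all derivatives of $W$ grow at most polynomially. Lemma~\ref{Llin}(ii) applied to~\eqref{eqV} gives $V=O(r^{a/2-1})$, so that $b_r=O(1)$. Applied to $V_{rrr}-bV_r=(\frac a3+b_r)V$, it gives $V_r=O(r^{a/2-2})$. It follows that $V_{rrr}$, and by interpolation $V_{rr}$, are $O(r^{a/2-1})$. Now~\eqref{eqV} reads
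\[
W_r=-\frac a{3b}W+O(r^{\frac a2-2}).
\]
Thus $W$ is bounded and $b=\frac r3+O(1)$. Then $(r^aW)_r=O(r^{3a/2-2})$ is integrable, so $W=O(r^{-a})$. If $W^{(j)}=O(r^{-a-j})$ for $j\le n$, differentiating~\eqref{eqV} $n$ times gives $(\partial_r^2-b)W^{(n+1)}=O(r^{-a-n})$. By Lemma~\ref{Llin}(ii), $W^{(n+1)}=O(r^{-a-n-1})$. With Step~1, this proves $W\in S^{-a}$.
\end{proof}

\section{The linearized equation}\label{sL}

From here on, $p\ge6$ is any integer and $W$ is a profile. The equation for $U$ converts $\sigma$-derivatives into $x$-derivatives, so
\begin{equation}\label{Ubound}
|\partial_\sigma^i\partial_x^lU|\lesssim(\sigma^{\frac13}+|x|)^{-a-3i-l}.
\end{equation}
Let $\xi=\sigma^{-1/3}x$, $q=pW^{p-1}\in S^{-2}$ and
\[
\mathcal Lg=-g_\sigma+g_{xxx}+(pU^{p-1}g)_x,\qquad\text{so that}\qquad\mathcal L(\sigma^\lambda F(\xi))=\sigma^{\lambda-1}L_\lambda F .
\]

Let $\mathcal S_\mu^\nu$ be the space of finite sums $\sum_j\sigma^\mu(\log\sigma)^jF_j(\xi)$, with $F_j$ real and $F_j\in S^{\nu'}$ for all $\nu'>\nu$. We call a function \emph{regular} if all its derivatives are bounded on $(0,1]\times I$ for every compact $I\subset(-\infty,0)$. We denote by $\mathcal R_\mu^\nu$ the space of regular elements of $\mathcal S_\mu^\nu$. By~\eqref{Ubound}, $U\in\mathcal R_{-a/3}^{-a}$.

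Let $\Lambda=\sigma\partial_\sigma+\frac13x\partial_x$. If $g\in\mathcal R_\mu^\nu$, then $(\Lambda-\mu)^jg$ is regular for all $j$ and vanishes for large $j$. Scaling therefore gives, for $\epsilon>0$ and $(\sigma,x)$ bounded,
\begin{equation}\label{regbound}
|\partial_\sigma^i\partial_x^lg|\lesssim(\sigma^{\frac13}+|x|)^{3\mu-3i-l-\epsilon}\qquad\text{if }x\le\sigma^{\frac13}.
\end{equation}

\begin{lem}\label{Lsolve}
\begin{enumerate}[{\rm (i)}]
\item If $\nu\ge-1$ and $f\in\mathcal R_\mu^\nu$, then $f=g_x$ for some $g\in\mathcal R_{\mu+1/3}^{\nu+1}$.
\item If $\nu\ge3\mu$ and $f\in\mathcal R_{\mu-1}^\nu$, then $f=\mathcal Lg$ for some $g\in\mathcal R_\mu^\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), let $\mu'=\mu+\frac13$ and $g_0=\int_0^xf\in\mathcal S_{\mu'}^{\nu+1}$. Write $g_0=g_1+c(\sigma)$, where $g_1=\int_{-1}^xf$ is regular. For large $j$, the function $(\sigma\partial_\sigma-\mu')^jc=-(\Lambda-\mu')^jg_1$ is smooth up to $\sigma=0$. Integrating this Euler equation, we find that $c-\sigma^{\mu'}P(\log\sigma)$ is smooth up to $\sigma=0$ for some polynomial $P$. We take $g=g_0-\sigma^{\mu'}P(\log\sigma)$.

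We prove (ii) in four steps. We shall use the following observation:
\begin{equation}\label{improve}
\text{if $F\in\textstyle\bigcup_{\nu''}S^{\nu''}$, $L_\mu F\in S^{\nu'}$ and $\nu'>3\mu$, then $F\in S^{\nu'}$.}
\end{equation}
Indeed, if $F\in S^{\nu''}$ then $(\frac\xi3\partial_\xi-\mu)F\in S^{\max(\nu',\nu''-3)}$, and we integrate and iterate.

\Step1 Solutions near $+\infty$.\quad
Let $G\in S^{\nu_0}$, with $\nu_0-3\mu\notin3\mathbb Z$. On symbols of order $\nu'$ on $[1,\infty)$, we invert $\frac\xi3\partial_\xi-\lambda$ by
\[
I_\lambda G=3\xi^{3\lambda}\int_{\xi_0}^\xi\zeta^{-3\lambda-1}G(\zeta)\,d\zeta ,
\]
with $\xi_0=1$ if $\nu'>3\Re\lambda$ and $\xi_0=\infty$ if $\nu'<3\Re\lambda$. For $\lambda$ near $\mu$, set $F_0=I_\lambda G$ and $F_{n+1}=-I_\lambda(F_n'''+(qF_n)')$, so that $F_n$ has order $\nu_0-3n$. A long partial sum of the $F_n$ solves $L_\lambda F=G$ up to an error which Lemma~\ref{Llin}(i) removes. By uniqueness, the result does not depend on the length of the sum. It is therefore a symbol of order $\nu_0$ on $[1,\infty)$. We extend it to $\R$ by the ODE and call it $F_\lambda^G$. It is holomorphic in $\lambda$ near $\mu$.

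Starting instead from $F_0=\xi^{3\lambda}$, and always taking $\xi_0=\infty$, we obtain a solution $F_\lambda^+\sim\xi^{3\lambda}$ of $L_\lambda F=0$. It is entire in $\lambda$ and is a symbol on $[1,\infty)$.

\Step2 Solutions near $-\infty$.\quad
Fix a real $\mu_-<-1-\|q'\|_{L^\infty}$, and let $D$ be an open disc containing $\mu$ and $\mu_-$. In terms of $r=-\xi$ and $V=F_r$, the equation $L_\lambda F=G$ reads
\begin{equation}\label{left}
V_{rr}-\tfrac r3V=-G-\lambda F-(qF)_r,\qquad F=F(R)+\int_R^rV .
\end{equation}
Let $\nu_1>\max(\nu_0,1,16\sup_D|\lambda|)$, and let $R$ be large. By the maximum principle, the Dirichlet inverse of $\partial_r^2-\frac r3$ on $[R,\infty)$ sends functions bounded by $r^{\nu_1}$ to functions bounded by $4r^{\nu_1-1}$. For given $F(R)$ and $V(R)$, equation~\eqref{left} is thus a contraction for the norm $\sup r^{1-\nu_1}|V|$. Its solution is holomorphic in $\lambda\in D$. Differentiating~\eqref{left} and using Lemma~\ref{Llin}(ii) repeatedly, we see that $F$ is a symbol of order $\nu_1$ on $r\ge R$. These solutions are characterized by one condition
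\[
\ell_\lambda(F)=\beta_G(\lambda),
\]
where $\ell_\lambda$ is a linear form in $(F,F_r,F_{rr})(R)$. Both $\ell_\lambda$ and $\beta_G$ are holomorphic in $D$, the form $\ell_\lambda$ does not depend on $G$, and $\beta_0=0$.

\Step3 Matching.\quad
The holomorphic function $\mathcal D(\lambda)=\ell_\lambda(F_\lambda^+)$ does not vanish at $\mu_-$. Otherwise $F=F_{\mu_-}^+$ would belong to $S^{-1}$ by~\eqref{improve}, and
\[
0=\int FL_{\mu_-}F=\int\big(\tfrac12q'-\mu_--\tfrac16\big)F^2>0 .
\]
Consequently
\[
F_\lambda=F_\lambda^G+\frac{\beta_G(\lambda)-\ell_\lambda(F_\lambda^G)}{\mathcal D(\lambda)}F_\lambda^+
\]
is meromorphic near $\mu$ with values in $S^{\nu_1}$, and $L_\lambda F_\lambda=G$. The real part of the residue at $\lambda=\mu$ of $j!\,(\lambda-\mu)^{-j-1}\sigma^\lambda F_\lambda(\xi)$ belongs to $\mathcal S_\mu^{\nu_1}$. For real $G$, its image under $\mathcal L$ is $\sigma^{\mu-1}(\log\sigma)^jG$. By linearity we obtain a solution $g=\sum\sigma^\mu(\log\sigma)^jF_j\in\mathcal S_\mu^{\nu_1}$ of $\mathcal Lg=f$.

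\Step4 Order and regularity.\quad
The functions $L_\mu F_j-(j+1)F_{j+1}$ are the coefficients of $f$. So~\eqref{improve} and a descending induction on $j$ give $g\in\mathcal S_\mu^\nu$. For $x$ in a compact subset of $(-\infty,0)$, we have $|\partial_x^lg|\le C_l\sigma^{-M}$ with $M$ independent of $l$. Since $U$ and $f$ are regular, integrating $g_\sigma=g_{xxx}+(pU^{p-1}g)_x-f$ from $\sigma=1$ lowers $M$ by one. After finitely many steps all the $\partial_x^lg$ are bounded. The equation then bounds the $\sigma$-derivatives.
\end{proof}

\section{Construction and estimates of the ansatz}\label{sA}

Fix $d,s,k$ as in Theorem~\ref{T2}, and set
\[
\sigma=|y|^k-t,\qquad\varrho=\min\{1,\sigma^{\frac13}+|x|\}.
\]
Functions of $(\sigma,x)$, such as $U$, are now viewed as functions of $(t,x,y)$. The symbol $\partial^\beta$ denotes a derivative in $(x,y)$, and $D^\beta$ a derivative in $(t,x,y)$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Put
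\[
\theta=\chi(-x)\chi(-|y|),\qquad\Theta=\chi(x)\theta,\qquad\mathcal K=\{|x|\le2,\ |y|\le2\}.
\]
By~\eqref{Ubound} and the bound $|\partial^\beta|y|^k|\lesssim\varrho^{3-|\beta|}$ on $\mathcal K$,
\begin{equation}\label{U0}
|\partial^\beta(\Theta U)|\lesssim\varrho^{-a-|\beta|},\qquad|\beta|\le s+1 .
\end{equation}

\begin{prop}\label{Pans}
For every integer $N\ge1$ there are smooth functions $\UU$ and $E$ on $[-1,0)\times\R^{1+d}$ such that $\UU$, $\partial_x^{-1}\UU$ and $E$ are supported in $\mathcal K$,
\begin{equation}\label{eqUU}
\UU_t+\partial_x(\UU_{xx}+\UU^p)+\partial_x^{-1}\Delta_y\UU=\partial_xE,
\end{equation}
and, for $|\beta|\le s+1$,
\begin{align}
|\partial^\beta(\UU-\Theta U)|&\le C_N|t|^{-\frac{|\beta|+1}k}\varrho^{3-a-|\beta|},\label{A1}\\
|\partial^\beta E|&\le C_N|t|^{-\frac12}(\sigma+x_+^3)^N.\label{A2}
\end{align}
In addition, $\|\UU_t\|_{H^s(\{|(x,y)|>\epsilon\})}\le C_{N,\epsilon}|t|^{-1/2}$ for every $\epsilon>0$.
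\end{prop}

\begin{proof}
All estimates are for $-1\le t<0$ and $(x,y)\in\mathcal K$. We use the local form of the equation,
\[
\EE(v)=\partial_x\big(v_t+v_{xxx}+(v^p)_x\big)+\Delta_yv .
\]

\Step1 Expansion near the singular point.\quad
Let $\mathcal A_\gamma^\nu$ be the span of the functions $|y|^ng(\sigma,x)$, where $n\ge0$ is even, $g\in\mathcal R_\mu^\nu$ and $3\mu+3n/k=\gamma$. The two indices add under multiplication, and $\partial_x$ lowers both by $1$. The formula
\[
\Delta_y(|y|^ng)=n(n+d-2)|y|^{n-2}g+k(2n+k+d-2)|y|^{n+k-2}g_\sigma+k^2|y|^{n+2k-2}g_{\sigma\sigma}
\]
shows that $\Delta_y$ maps $\mathcal A_\gamma^\nu$ to $\mathcal A_{\gamma-6/k}^\nu$. Since $|y|\le\sigma^{1/k}$, the definition of $\mathcal S^\nu_\mu$ and~\eqref{regbound} give, for $f\in\mathcal A_\gamma^\nu$,
\begin{align}
|\partial_x^l\partial_y^\alpha f|&\lesssim\sigma^{\frac{\gamma-\nu}3-\frac{|\alpha|+1}k}\varrho^{\nu-l},\label{B1}\\
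|D^\beta f|&\lesssim\varrho^{\gamma-\frac1k-3|\beta|}\qquad\text{if }x\le\sigma^{\frac13}.\label{B2}
\end{align}

Let $\gamma_j=-a+j(4-\frac6k)$ and $v_0=U$. For $j\ge1$ we define $v_j\in\mathcal A_{\gamma_j}^{\gamma_j}$ inductively by
\[
\mathcal Lv_j=-f_j-\partial_x\sum_{\substack{j_1+\dots+j_p=j\\ j_1,\dots,j_p<j}}v_{j_1}\cdots v_{j_p},\qquad\partial_xf_j=\Delta_yv_{j-1}.
\]
Lemma~\ref{Lsolve}(i) provides $f_j\in\mathcal A_{\gamma_j-3}^{\gamma_{j-1}+1}$. As $pa=a+2$, the whole right-hand side lies in $\mathcal A_{\gamma_j-3}^{\gamma_j}$. Lemma~\ref{Lsolve}(ii) applies to each of its terms, because $n\ge0$ implies $3\mu\le\gamma_j$.

For $v^J=v_0+\dots+v_J$ we get
\[
\EE(v^J)=\Delta_yv_J+\partial_x^2\sum_{\substack{j_1+\dots+j_p>J\\ j_1,\dots,j_p\le J}}v_{j_1}\cdots v_{j_p}.
\]
Since $\gamma_J\ge3J-a$, estimates~\eqref{B1} and~\eqref{B2} yield
\begin{equation}\label{resJ}
\begin{aligned}
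|\partial_x^l\partial_y^\alpha\EE(v^J)|&\lesssim\sigma^{-\frac{|\alpha|+3}k}\varrho^{3J-2-l},\\
|D^\beta\EE(v^J)|&\lesssim\varrho^{3J-3-3|\beta|}\qquad\text{if }x\le\sigma^{\frac13}.
\end{aligned}
\end{equation}

\Step2 Closing the ansatz on the left.\quad
Fix an integer $M$ with $2M\ge kN+s+4$. Define $\Gamma_0=3J-3$ and $\Gamma_{n+1}=\Gamma_n-6n-12$. Choose $J$ so large that $\Gamma_M\ge3(2M+s+8)$.

We work in the region $x\le|t|^{1/3}$, starting from $w_0=\chi(x)v^J$. Suppose that $w_n$ is radial in $y$, vanishes for $x\le-2$, and satisfies
\begin{equation}\label{ind}
\EE(w_n)=|y|^{2n}e_n(t,x)+O(|y|^{2n+2}),\qquad|D^\beta\EE(w_n)|\lesssim\varrho^{\Gamma_n-3|\beta|}\ \text{ for }3|\beta|\le\Gamma_n .
\end{equation}
This holds for $n=0$ by~\eqref{B2} and~\eqref{resJ}. Set
\[
w_{n+1}=w_n+|y|^{2n+2}c_{n+1},\qquad c_{n+1}=-\frac{e_n}{(2n+2)(2n+d)} .
\]
The term $\Delta_y(|y|^{2n+2}c_{n+1})$ cancels $|y|^{2n}e_n$, and all other new terms are $O(|y|^{2n+2})$. Evaluating~\eqref{ind} at $y=0$, we find
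\begin{equation}\label{cn}
|D^\beta c_{n+1}|\lesssim(|t|^{\frac13}+|x|)^{\Gamma_n-6n-3|\beta|}\qquad\text{for }3|\beta|\le\Gamma_n-6n .
\end{equation}
The new terms in $\EE$ contain at most four derivatives of $c_{n+1}$, and $|D^\beta(w_n^{p-1})|\lesssim\varrho^{-3-3|\beta|}$. So~\eqref{ind} holds at rank $n+1$. We stop at rank $M$ and define, for all $x\le2$,
\[
v=\chi(x)v^J+\chi\big(-1-|t|^{-\frac13}x\big)\sum_{n=1}^M|y|^{2n}c_n(t,x).
\]

For $x\le0$ we have $v=w_M$. There $\EE(v)$ vanishes to order $2M$ at $y=0$, and its derivatives of order at most $2M+s+4$ are bounded. Hence $|\partial^\beta\EE(v)|\lesssim|y|^{kN}\le\sigma^N$ for $|\beta|\le s+4$. For $x\ge0$ we use~\eqref{resJ} and~\eqref{cn}. Altogether, for $|\beta|\le s+4$,
\begin{equation}\label{resv}
|\partial^\beta\EE(v)|\lesssim|t|^{-\frac12}(\sigma+x_+^3)^N .
\end{equation}
Since $\gamma_j\ge3-a$ for $j\ge1$, we also have, for $l+|\alpha|\le s+4$,
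\begin{equation}\label{vbound}
|\partial_x^l\partial_y^\alpha(v-\chi U)|\lesssim|t|^{-\frac{|\alpha|+1}k}\varrho^{3-a-l},\qquad
|\partial_x^l\partial_y^\alpha v|\lesssim|t|^{-\frac{|\alpha|+1}k}\varrho^{-a-l}.
\end{equation}

\Step3 The remaining cutoffs.\quad
Let $\mathcal I$ denote integration in $x$ from $-2$. Put $\Psi=\mathcal I^2v$ and
\[
\UU=\partial_x^2(\theta\Psi),\qquad E=\partial_x(\theta\Psi_t)+\UU_{xx}+\UU^p+\Delta_y(\theta\Psi).
\]
The support properties and~\eqref{eqUU} are clear. As $a<1$,~\eqref{vbound} gives $|\partial_y^\alpha\mathcal Iv|\lesssim|t|^{-(|\alpha|+1)/k}$, and~\eqref{A1} follows.

To prove~\eqref{A2} we distinguish three regions. If $x\le1$ and $|y|\le1$, then $E=\mathcal I^2\EE(v)$, and we apply~\eqref{resv}. If $|y|\ge1$, then $\sigma\ge1$ and all the terms are bounded. If $x\ge1$, we use
\begin{equation}\label{Psit}
\Psi_t=\mathcal I^3\EE(v)-v_x-\mathcal I(v^p)-\Delta_y\mathcal I^3v .
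\end{equation}
For $|\alpha|\le s+2$,
\[
|\partial_y^\alpha\mathcal I(v^p)|\lesssim|t|^{-\frac{s+2+p}k}\int_{-2}^2\varrho^{-2-a}dx\lesssim|t|^{-\frac1{30}-\frac{1+a}3}\le|t|^{-\frac12}.
\]
With~\eqref{resv} and~\eqref{vbound}, this shows that the derivatives of $\Psi_t$ of order at most $s+2$ are $O(|t|^{-1/2})$ on $x\ge\epsilon$, for each $\epsilon>0$. This completes the proof of~\eqref{A2}. It also gives the bound on $\UU_t$ for $x\ge\epsilon$. For $x\le-\epsilon$ or $|y|\ge\epsilon$, the derivatives of $\UU_t$ of order at most $s$ are bounded.
\end{proof}

\section{Estimates of the approximate solutions}\label{sE}

Let $T_n=-\frac1n$, and let $u_n$ be the solution of~\eqref{KP} with $u_n(T_n)=\UU(T_n)$. These data belong to $X^{s'}$ for all $s'$, which justifies the computations below.

\begin{lem}\label{Lback}
If $N$ is large enough, there exist $t_0<0$ and $C$ such that, for all large $n$, the solution $u_n$ exists on $[t_0,T_n]$ and satisfies there
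\begin{equation}\label{back}
\|u_n(t)-\UU(t)\|_{X^s}\le C|t|^{\frac12}.
\end{equation}
\end{lem}

\begin{proof}
Write $u=u_n=\UU+\eta$, so that $\eta(T_n)=0$ and
\begin{equation}\label{eqeta}
\eta_t+\eta_{xxx}+\partial_x^{-1}\Delta_y\eta=-\partial_x(u^p-\UU^p+E).
\end{equation}
We shall choose a large $K\ge d+3$, then a small $\delta>0$, and finally $N$. Constants denoted by $C_0$ do not depend on $K$, $\delta$, $N$. Constants denoted by $C$ may depend on them. None depends on $n$.

\Step1 The weights.\quad
Define
\[
\psi=x_+^3+\frac1{1+e^{-x}}\,\frac{|y|^k}{1+|y|^k},\qquad\varphi=|t|+\delta\psi,
\]
and, for $0\le j\le s$,
\[
K_j=K+2(s-j),\qquad m_j=1+\varphi^{-K_j}.
\]
Considering $x\le1$ and $x\ge1$ separately, one checks that
\[
|\nabla_y\psi|^2\le C_0\psi_x,\qquad|\partial_x^i\psi|\le C_0\psi^{1-\frac i3}\quad(i=1,2,3).
\]
Hence $\partial_tm_j=K_j\varphi^{-K_j-1}$, $\partial_xm_j\le0$ and, if $\delta$ is small in terms of $K$,
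\begin{equation}\label{w1}
|\partial_x^3m_j|+\frac{|\nabla_ym_j|^2}{|\partial_xm_j|}\le\frac{K_j}2\varphi^{-K_j-1},\qquad
|\partial_xm_j|\le\varphi^{-K_j-\frac13}\le|t|^{-\frac13}m_j .
\end{equation}
Since $\varrho^{-3}\le C_0(1+\varphi^{-1})$, we have for $0\le i\le j$
\begin{equation}\label{w2}
\varrho^{-3}m_j+\varrho^{-2}|\partial_xm_j|\le C_0(1+\varphi^{-K_j-1}),\qquad\varrho^{-2(j-i)}m_j\le C_0m_i .
\end{equation}
On $\mathcal K$ we have $\sigma+x_+^3\le C\varphi$. We take $2N\ge K+2s$, so that~\eqref{A2} gives
\begin{equation}\label{w3}
\int m_j|\partial^\beta E|^2\le C|t|^{-1},\qquad|\beta|\le s+1 .
\end{equation}

Set
\[
\mathcal H(t)=\sum_{|\alpha|\le s}\int m_{|\alpha|}|\partial^\alpha\eta|^2\ \ge\ \sum_{|\alpha|\le s}\|\partial^\alpha\eta\|_{L^2}^2 .
\]
We argue on an interval $[t,T_n]$ on which $\mathcal H\le1$.

\Step2 The nonlinear terms.\quad
We first claim that
\begin{equation}\label{point}
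|\partial^\beta\eta|\le C\varrho^3\qquad\text{for }|\beta|\le\tfrac{s+1}2 .
\end{equation}
Where $\varrho=1$, this is Sobolev's inequality. Around a point where $\varrho<1$, consider the ball of radius $\varrho^3$. On this ball $\varphi\le C\varrho^3$, so the $H^s$ norm of $\eta$ there is at most $C\varrho^{3K/2}$. Sobolev's inequality on the ball loses a factor $\varrho^{-3(d+1)/2}$, and~\eqref{point} follows from $K\ge d+3$.

By~\eqref{U0}, \eqref{A1} and~\eqref{point}, the following holds. Let $P$ be a product of $p-1$ derivatives of $\UU$ or $\eta$, of total order $l\le s+1$, in which each factor $\eta$ carries at most $\frac{s+1}2$ derivatives. Then
\begin{equation}\label{prod}
|P|\le\varrho^{-2-l}\big(C_0+C|t|^{-\frac16}\varrho^3\big).
\end{equation}
Here we used $(p-1)a=2$ and $(s+p)/k\le\frac16$. We expand $\partial^\alpha\partial_x(u^p-\UU^p)$ and single out in each term the factor $\eta$ with the most derivatives. For $|\alpha|\le s$ this gives
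\begin{equation}\label{leib}
\begin{gathered}
\partial^\alpha\partial_x(u^p-\UU^p)=pu^{p-1}\partial_x\partial^\alpha\eta+\sum_{|\gamma|\le|\alpha|}P_{\alpha\gamma}\partial^\gamma\eta,\\
|P_{\alpha\gamma}|\le\big(C_0\varrho^{-3}+C|t|^{-\frac16}\big)\varrho^{-(|\alpha|-|\gamma|)}.
\end{gathered}
\end{equation}

\Step3 The energy estimate.\quad
Let $|\alpha|=j$, $g=\partial^\alpha\eta$, $m=m_j$ and $G=\partial_x^{-1}\nabla_yg$. Integrating by parts in~\eqref{eqeta}, we obtain
\begin{multline*}
\frac d{dt}\int mg^2=\int(m_t+m_{xxx})g^2+\int|m_x|\big(3g_x^2+|G|^2\big)+2\int g\,\nabla_ym\cdot G\\
-2\int mg\,\partial^\alpha\partial_x(u^p-\UU^p+E).
\end{multline*}
The sign of the term $|m_x||G|^2$ is where the KP-II structure is used. By~\eqref{w1}, the first three integrals add up to at least $\frac K2\int\varphi^{-K_j-1}g^2$.

In the last integral we insert~\eqref{leib}. The leading term contributes $p\int(mu^{p-1})_xg^2$. By~\eqref{w1}, \eqref{w2} and~\eqref{prod},
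\[
|(mu^{p-1})_x|\le C_0\varphi^{-K_j-1}+C|t|^{-\frac12}m .
\]
For the other terms, with $i=|\gamma|$, the second bound in~\eqref{w2} gives
\[
2m|P_{\alpha\gamma}||g\,\partial^\gamma\eta|\le\big(C_0\varrho^{-3}+C|t|^{-\frac16}\big)\big(m_jg^2+m_i|\partial^\gamma\eta|^2\big),
\]
and we then apply the first bound in~\eqref{w2}. Summing over $\alpha$ and using~\eqref{w3}, we arrive at
\[
-\frac{d\mathcal H}{dt}\le\Big(C_0-\frac K2\Big)\sum_{|\alpha|\le s}\int\varphi^{-K_{|\alpha|}-1}|\partial^\alpha\eta|^2+C|t|^{-\frac12}\big(\mathcal H+\mathcal H^{\frac12}\big).
\]
We fix $K\ge2C_0$. As $\mathcal H(T_n)=0$, it follows that $\mathcal H^{1/2}\le C|t|^{1/2}$. This improves the assumption $\mathcal H\le1$ on an interval $[t_0,T_n]$, with $t_0$ independent of $n$. In particular $u_n$ exists on that interval.

\Step4 The antiderivative.\quad
Expand $\partial^\alpha(u^p-\UU^p)$ as in Step~2. Since $K\ge4$, the weights absorb the negative powers of $\varrho$ in~\eqref{prod}, so that $\|u^p-\UU^p\|_{H^s}\le C|t|^{-1/6}\mathcal H^{1/2}$. Also $\|E\|_{H^s}\le C|t|^{-1/2}$. The linear group is unitary on $H^s$, so Duhamel's formula for~\eqref{eqeta} gives $\|\partial_x^{-1}\eta\|_{H^s}\le C|t|^{1/2}$.
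\end{proof}

\section{Proof of Theorems~\ref{T1} and~\ref{T2}}\label{sF}

Let $t_1\in(t_0,0)$. By Lemma~\ref{Lback}, for large $n$ the sequence $(u_n)$ is bounded in $L^\infty((t_0,t_1),X^s)$. By the equation, $(\partial_tu_n)$ is bounded in $L^\infty((t_0,t_1),H^{s-3})$. The Arzel\`a--Ascoli theorem and a diagonal argument give a subsequence which converges locally uniformly on $[t_0,0)\times\R^{1+d}$, and weakly in $X^s$ at each time. Its limit $u$ solves~\eqref{KP} and satisfies
\begin{equation}\label{lim}
\|u(t)-\UU(t)\|_{X^s}\le C|t|^{\frac12},\qquad t_0\le t<0 .
\end{equation}
An $L^2$ estimate for the difference of two solutions shows uniqueness in $L^\infty_{\rm loc}([t_0,0),X^s)$. So $u$ coincides locally with the solution given by the Cauchy theory, and $u\in C([t_0,0),X^s)$.

Estimate~\eqref{main} follows from~\eqref{lim} and~\eqref{A1}. By~\eqref{defU}, as $t\uparrow0$,
\[
\|\Theta U\|_{L^\infty}\sim|t|^{-\frac a3}\|W\|_{L^\infty}
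\]
(we take $0\le\chi\le1$), and
\[
\|\partial_x(\Theta U)\|_{L^2}^2\sim|t|^{-\frac{2a+1}3+\frac dk}\,\|W'\|_{L^2}^2\int_{\R^d}(1+|y|^k)^{-\frac{2a+1}3}dy .
\]
Our choice of $k$ ensures that $\frac2k<\frac a3$ and $\frac2k<\frac{2a+1}6-\frac d{2k}$. The error in~\eqref{main} is thus negligible, and~\eqref{rates} follows. Finally, Proposition~\ref{Pans} shows that $\UU_t$ is integrable in time with values in $H^s(\{|(x,y)|>\epsilon\})$. With~\eqref{lim}, this gives the convergence of $u(t)$ in that space.

Theorem~\ref{T2} is proved, and Theorem~\ref{T1} follows from it and Proposition~\ref{Pprof}.\qed

\end{document}
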